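# On the role of the Allee effect in the abrupt extinction of a species: Toom's model has a discontinuous phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discrete time metapopulations on $\mathbb Z^d$, $d\ge2$, with a strong Allee effect. In the plane, each site is colonized from three sites, and a single occupied site is never enough. For every attractive rule of this kind with spontaneous local extinctions, we prove that the species has positive density *at* the critical point, so the equilibrium density jumps to zero. In particular, Toom's North-East-Center rule with one-sided noise has a discontinuous phase transition. No parameter is assumed large or small.

We deduce that the size of migrating flocks can decide the order of the transition. We also prove that directed triangular bootstrap percolation, a model of habitat destruction, has a discontinuous transition. The main step is to show that extinction is equivalent to a finite-size condition.

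*AMS subject classifications.* Primary 60K35; secondary 82C22, 82C26.

*Key words.* Probabilistic cellular automata, first-order phase transition, metapopulation models, Allee effect, mass migration, Toom's rule, bootstrap percolation.

## 1. Introduction

A species living in a fragmented habitat persists when new colonies are founded as fast as old ones disappear. Under a strong *Allee effect*, a group that is too small cannot found a colony; see [10].

Borrello [7] studied this phenomenon with attractive particle systems on $\mathbb Z^d$. He proved that a strong enough Allee effect causes extinction, and that migration in large flocks can restore survival. Related patch models are treated in [13]. These results give a critical value separating survival from extinction. They leave open *how* the species disappears: its equilibrium density may decline continuously to zero, or collapse from a positive level.

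Without an Allee effect the decline is continuous, because the critical contact process dies out [6]. With a strong Allee effect, mean-field equations predict a collapse. Chatterjee and Durrett ([8], Question Q2) list this discontinuity among three basic questions on particle systems with sexual reproduction. It has been proved on homogeneous trees [8, 12]. Bessonov and Durrett [4] expect it for a planar model and describe its proof as a difficult problem. A recent preprint [11] announces it for two one-dimensional models under sufficiently fast stirring. We know of no earlier proof for a model of sexual reproduction on $\mathbb Z^d$, $d\ge2$.

The classical example is *Toom's model*. A site $z\in\mathbb Z^2$ is occupied with probability $1-\phi$ if at least two of the sites $z$, $z+(1,0)$, $z+(0,1)$ were occupied at the previous time. Otherwise it is empty. This is the discrete time threshold-two contact process of [8] on the North-East-Center neighborhood. Starting from the full configuration, the following is known.

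**Theorem 1.1** (Toom [21], Hartarsky [17]). *There exists $0<\phi_c<1$ such that the density of occupied sites has a positive limit if $\phi<\phi_c$, and decays exponentially in time if $\phi>\phi_c$.*

Simulations give $\phi_c\approx0.053$ [19], and the transition has been believed to be of first order since the work of Bennett and Grinstein [3]. We prove that it is.

In Section 2 we fix the notation and recall three classical tools.

In Section 3 we introduce *Model I*. In the plane it consists of all attractive rules on Toom's neighborhood in which one occupied site is never enough and colonies can die spontaneously. Theorem 3.1, our main result, states that the set of parameters giving extinction is open. Hence the species survives at every critical point.

In Section 4 we introduce *Model II*, in which individuals migrate in flocks. Extinction is gradual if one flock exceeds the Allee threshold, and abrupt if two flocks are needed (Theorem 4.1).

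In Section 5 we introduce *Model III*, in which some sites are destroyed forever. It is the directed triangular bootstrap percolation of Balister, Bollobás, Przykucki and Smith [2], who asked which subcritical bootstrap models have a continuous transition. A discontinuity was known for the spiral model [20], which is built from crossing critical oriented percolation clusters. We prove it for the main example of [2], by a different mechanism (Theorem 5.1).

The proofs are in Section 6. In space-time, a face of a large empty box advances along any oriented path whose outward steps land on empty points. If such paths are steep enough, which is a finite-size condition, empty boxes grow forever. If they are not, an empty cluster of width $r$ would make the best path across a slab of width about $2r$ exceed its mean by an amount of order $r$. We show that the probabilities of such an excess are summable over geometric scales, so wide clusters are too rare to empty the lattice.

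Several ingredients have earlier sources. Finite-size conditions are used in [5, 6] to decide the critical case, there for survival rather than extinction. Growing boxes are standard in bootstrap percolation [1], and the space-time correspondence with bootstrap percolation is developed in [17]. The summability comes from an inequality of Kesten and Hammersley [15]. We were also guided by the theorem of Chayes, Pemantle and Peres [9] that fractal percolation of zero area has no directed crossing.

Our proof needs two empty source sites to make a site empty with certainty. It does not cover the continuous time models of [7], the quadratic contact process, or Toom's rule with two-sided noise.

## 2. Background and tools

Let $d\ge2$ and $I=\{0,1,\dots,d\}$. Let $f_1,\dots,f_d$ be the canonical basis of $\mathbb Z^d$, and put $f_0=0$. The *sources* of $z\in\mathbb Z^d$ are the sites $z+f_i$, $i\in I$. We write $\eta_t(z)=1$ if $z$ hosts a colony at time $t$, and $\eta_t(z)=0$ otherwise.

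Let $\pi$ be a nondecreasing function from the subsets of $I$ to $[0,1]$, with $\pi(\emptyset)=0$. Take independent variables $U_{z,t}$, $(z,t)\in\mathbb Z^d\times\mathbb Z$, uniform on $(0,1)$. The process is defined by
$$
\eta_t(z)=1\iff U_{z,t}\le\pi\big(\{i\in I:\eta_{t-1}(z+f_i)=1\}\big).\tag{2.1}
$$
It is attractive, and the empty configuration is absorbing. Started from $\eta_0\equiv1$, it decreases in law to the upper invariant measure, whose density is
$$
\rho=\lim_{t\to\infty}\mathbb P(\eta_t(0)=1).
$$
The density is nondecreasing in $\pi$. It is upper semicontinuous, as a decreasing limit of continuous functions.

**Definition 2.1.** The species *survives* if $\rho>0$, and *becomes extinct* if $\rho=0$.

Thus extinction means convergence to the empty configuration from every initial state. We use the following results.

**Theorem 2.2** (Toom [21], Theorems 5 and 6; see also [19]). *Let $\pi(J)=1-\phi$ for $|J|\ge d$, and $\pi(J)=0$ otherwise. Then $\rho\to1$ as $\phi\to0$.*

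Toom's hypothesis is that the convex hulls of the minimal sets of sources producing a $1$ have no common point. Here these hulls are the facets of a simplex.

**Theorem 2.3** (Harris [16]). *Two events which are both increasing, or both decreasing, in a family of independent variables are nonnegatively correlated.*

**Theorem 2.4** (Knaster, Kuratowski and Mazurkiewicz [18]). *Let $D_i$, $i\in I$, be closed subsets of a simplex whose vertices are indexed by $I$. Suppose that for each nonempty $J\subset I$, the face spanned by the vertices in $J$ is contained in $\bigcup_{i\in J}D_i$. Then $\bigcap_{i\in I}D_i\neq\emptyset$.*

## 3. Model I: The basic model

The parameter set is
$$
\mathcal P=\{p=(a_0,\dots,a_d,b):\ 0\le a_i\le b<1\text{ for all }i\in I\},
$$
ordered coordinatewise. Model I is the process (2.1) with
$$
\pi(I)=b,\qquad \pi(I\setminus\{i\})=a_i,\qquad \pi(J)=0\ \text{ if }|J|\le d-1.\tag{3.1}
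$$
The condition $b<1$ means that a colony can disappear even in the best environment. For $d=2$, the last condition in (3.1) is the strong Allee effect: one occupied source cannot sustain or found a colony. We assume no symmetry between the sources.

**Theorem 3.1.** *Let $d\ge2$.*

(i) *The set $\{p\in\mathcal P:\rho(p)=0\}$ is open in $\mathcal P$.*

(ii) *If $\rho(p^*)>0$, the restriction of $\rho$ to $\{p\in\mathcal P:p\ge p^*\}$ is continuous.*

Along any monotone path from extinction to survival, the density therefore has exactly one jump.

**Corollary 3.2.** *Let $s\mapsto p(s)\in\mathcal P$ be continuous and nondecreasing on an interval. Suppose that there is extinction for some $s$ and survival for another. Then there exists $s_c$ such that*
$$
\rho(p(s))=0\ \text{ for }s<s_c,\qquad \rho(p(s))\ge\rho(p(s_c))>0\ \text{ for }s\ge s_c,
$$
*and the restriction of $s\mapsto\rho(p(s))$ to $\{s\ge s_c\}$ is continuous.*

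Toom's model is the case $d=2$ of the next statement.

**Theorem 3.3.** *Let $d\ge2$ and $a_0=\dots=a_d=b=1-\phi$. There exists $0<\phi_c<1$ such that $\rho$ is continuous and strictly positive on $[0,\phi_c]$, and vanishes on $(\phi_c,1]$. In particular $\rho(\phi_c)>0$.*

**Remark 3.4.** By Theorems 1.1 and 3.3, whenever Toom's model becomes extinct it does so exponentially fast. There is no value of $\phi$ at which the density decays slowly to zero.

**Remark 3.5.** The assumption $d\ge2$ is necessary. For $d=1$ the process of Theorem 3.3 is oriented site percolation, and $\rho(\phi_c)=0$ [5].

## 4. Model II: Mass migration

Let $d=2$. As in [7], fix an Allee threshold $N_A\ge1$ and a flock size $M\ge1$. In each season, the colony at $z$ is replaced by three flocks of $M$ individuals. One flock stays at $z$, and the others move to $z-f_1$ and $z-f_2$. Each flock survives the season with probability $\lambda\in(0,1)$, independently. A site hosts a colony in the next season if and only if it receives more than $N_A$ individuals.

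In [7] mass migration decides whether the species can survive. Here it also decides how the species disappears.

**Theorem 4.1.**

(i) *If $M>N_A$, there exists $0<\lambda_c<1$ such that the species survives if and only if $\lambda>\lambda_c$, and $\rho(\lambda)\to0$ as $\lambda\downarrow\lambda_c$.*

(ii) *If $N_A/2<M\le N_A$, there exists $0<\lambda_c'<1$ such that the species survives if and only if $\lambda\ge\lambda_c'$. The density jumps at $\lambda_c'$.*

(iii) *If $M\le N_A/2$, the species becomes extinct for every $\lambda<1$.*

The new part is (ii). Part (i) restates the known continuity of oriented percolation [5, 14].

## 5. Model III: Habitat destruction

Now the damage to the environment is permanent. Let $d=2$, and let the sources of $z$ be
$$
z+(1,0),\qquad z+(0,1),\qquad z+(-1,-1).
$$
These are three alternate neighbors of $z$ in the triangular lattice. Each site is destroyed with probability $h$, independently and once and for all. A site is occupied at time $t$ if and only if it is not destroyed and at least two of its sources were occupied at time $t-1$.

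Start from $\eta_0\equiv1$, and let $\rho(h)$ be the limiting density. The set of empty sites grows by the rule of directed triangular bootstrap percolation. By [2], the critical value $h_c=\sup\{h:\rho(h)>0\}$ lies in $(0,1)$.

**Theorem 5.1.** *The density $\rho$ is continuous and strictly positive on $[0,h_c]$, and vanishes on $(h_c,1]$. In particular $\rho(h_c)>0$.*

## 6. Proofs

Sections 6.1–6.5 concern Model I. We put $q=1-b>0$.

### 6.1. Space-time representation

Let $e_0,\dots,e_d$ be the canonical basis of $\mathbb Z^{d+1}$. We identify the point $x\in\mathbb Z^{d+1}$ with the site $-\sum_ix_if_i$ at time $\tau(x)=\sum_ix_i$. Its sources at the previous time are then the points $x-e_i$, which we call the *parents* of $x$. We write $U_x$ for the uniform variable at $x$.

For $A\subset\mathbb Z^{d+1}$, let $V(A)$ be the smallest subset of $A$ which contains every $x\in A$ satisfying one of the following conditions:

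- (R0) $U_x>b$;
- (R1) $U_x>a_i$ and $x-e_i\in V(A)$, for some $i$;
- (R2) two parents of $x$ belong to $V(A)$.

Thus $V(A)$ consists of the points emptied by what happens inside $A$. It increases with $A$ and with the variables $U_x$, and it decreases with $p$. It is a function of
$$
\omega_x=\big(\mathbf 1_{\{U_x>a_0\}},\dots,\mathbf 1_{\{U_x>a_d\}},\mathbf 1_{\{U_x>b\}}\big),\qquad x\in A,
$$
and this function does not depend on $p$. Each point of $V(A)$ is obtained by finitely many applications of the rules, so
$$
V(A)=\bigcup_{F\subset A,\ F\text{ finite}}V(F).\tag{6.1}
$$
The empty points of the process started from the full configuration at time $-t$ form the set $V(\{\tau>-t\})$. Hence, writing $V=V(\mathbb Z^{d+1})$,
$$
\rho=\mathbb P(0\notin V).
$$

### 6.2. Paths and moves

An *oriented path* has steps in $\{e_0,\dots,e_d\}$. For $i\in I$, we write "$x\to_i y$ in $A$" if there is an oriented path from $x$ to $y$ in which every step $e_i$ ends in $V(A)$. The other steps are unconstrained. We omit $A$ when $A=\mathbb Z^{d+1}$. These events are increasing in $U$, and concatenating paths in $A$ and in $A'$ gives a path in $A\cup A'$.

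We will use the following monotonicity:
$$
\text{if }-v\to_i0\text{ in }A,\quad 0\le v_i'\le v_i,\quad v_l'\ge v_l\text{ for }l\ne i,\quad\text{then }-v'\to_i0\text{ in }A.\tag{6.2}
$$
Indeed, the path from $-v$ contains a point with $i$th coordinate $-v_i'$. This point is reached from $-v'$ by unconstrained steps.

**Definition 6.1.** A *move of type $i$* consists of a linear form $u$, a number $\ell>0$, a finite set $F\subset\{-\ell<u\le0\}$, and a function $W$ of $(\omega_x)_{x\in F}$ with values in $\mathbb N^{d+1}$. We require that, for every value of $(\omega_x)_{x\in F}$,
$$
u(W)\ge\ell\qquad\text{and}\qquad -W\to_i0\text{ in }F.
$$
Its *mean* is $\mathbb EW$. Let $\Gamma_i(p)$ be the set of finite linear combinations, with positive coefficients, of means of moves of type $i$. A direction $w\in(0,\infty)^{d+1}$ is *$i$-good* if some $m\in\Gamma_i(p)$ satisfies
$$
\frac{m_i}{w_i}>\max_{l\ne i}\frac{m_l}{w_l}.\tag{6.3}
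$$

The definition of a move does not involve $p$, and its mean is continuous in $p$. Therefore
$$
\{(p,w):w\text{ is }i\text{-good for the parameter }p\}\quad\text{is open in }\mathcal P\times(0,\infty)^{d+1}.\tag{6.4}
$$

For example, let $i,j,k$ be distinct. Take $u(x)=x_j-x_k$, $\ell=1$, $F=\{0\}$ and $W=e_j+\mathbf 1_{\{U_0>b\}}e_i$. This is a move of type $i$, so
$$
e_j+qe_i\in\Gamma_i(p)\qquad\text{for all }j\ne i.\tag{6.5}
$$

**Lemma 6.2.** *Consider a move of type $i$ with linear form $u$ and mean $m$. There exist $C<\infty$ and deterministic $v^n\in\mathbb N^{d+1}$ such that $v^n/n\to m$ and, for all $n\ge1$,*
$$
\mathbb P\Big(-v^n\to_i0\text{ in }\big\{-\tfrac32nu(m)<u\le0\big\}\Big)\ge1-Cn^{-1/3}.
$$

*Proof.* Put $Y_0=0$, and let $Y_{n+1}-Y_n$ be the function $W$ evaluated on $(\omega_{x-Y_n})_{x\in F}$. The event $\{Y_1=y_1,\dots,Y_n=y_n\}$ depends only on the variables in $\{u>-u(y_n)\}$. On this event, the next increment reads only variables in $\{u\le-u(y_n)\}$. Hence the increments are independent copies of $W$.

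By concatenation, $-Y_n\to_i0$ in $\{-u(Y_n)<u\le0\}$. Since $W$ is bounded, Chebyshev's inequality shows that, with probability at least $1-Cn^{-1/3}$, every coordinate of $Y_n-nm$ has modulus at most $n^{2/3}$. For large $n$ this implies $u(Y_n)\le\frac32nu(m)$, because $u(m)>0$. Now apply (6.2) with
$$
v^n_i=\lfloor(nm_i-n^{2/3})^+\rfloor,\qquad v^n_l=\lceil nm_l+n^{2/3}\rceil\quad(l\ne i),
$$
and enlarge $C$ to cover small $n$. ∎

### 6.3. A condition for extinction

**Proposition 6.3.** *If some direction $w$ is $i$-good for every $i\in I$, then $\rho=0$.*

*Proof.* We build a sequence of growing boxes, each of which empties the next.

(I) *The boxes.* For each $i$, rescale the vector in (6.3) to get $m^{(i)}\in\Gamma_i(p)$ with $m^{(i)}_i>w_i$ and $m^{(i)}_l<w_l$ for $l\ne i$. Choose $\gamma>1$ such that $m^{(i)}_i>\gamma w_i$ for all $i$. With integer parts and inequalities taken coordinatewise, put
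$$
s^n=\lfloor\gamma^nw\rfloor,\qquad c^n=s^0+\dots+s^{n-1},\qquad B_n=\{x:c^n\le x\le c^{n+1}\},
$$
and
$$
E_{n,i}=\big\{c^n+s_i^ne_i\ \to_i\ c^{n+1}+s_i^{n+1}e_i\big\}.
$$

Write $m^{(i)}=\sum_\alpha\beta_\alpha m^\alpha$, where the $m^\alpha$ are means of moves. Apply Lemma 6.2 to each move with $\lceil\beta_\alpha\gamma^n\rceil$ steps, translate the paths and concatenate them. By a union bound, there is a deterministic $v=\gamma^nm^{(i)}+o(\gamma^n)$ such that $-v\to_i0$ with probability at least $1-C\gamma^{-n/3}$.

For large $n$ we have $v_i\ge s_i^{n+1}$ and $v_l\le s_l^n$ for $l\ne i$. By (6.2) and translation invariance,
$$
\mathbb P(E_{n,i})\ge1-C\gamma^{-n/3}\qquad\text{for large }n.\tag{6.6}
$$

(II) *If $B_n\subset V$ and all the events $E_{n,i}$, $i\in I$, occur, then $B_{n+1}\subset V$.*

Fix $i$ and a path realizing $E_{n,i}$. For $0\le t\le s_i^{n+1}$, let $y^t$ be the first point of the path with $i$th coordinate $c_i^{n+1}+t$, and put
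$$
Q_t=\{x:y^t\le x\le c^{n+1}+te_i\}.
$$
The set $Q_0$ is a face of $B_n$, so $Q_0\subset V$. Suppose that $Q_{t-1}\subset V$. The point $y^t$ is the end of a step $e_i$, so $y^t\in V$. Every other $x\in Q_t$ has the parent $x-e_i$ in $Q_{t-1}$, and another parent in $Q_t$. By (R2) and induction on $\tau(x)$, we get $Q_t\subset V$.

In particular $c^{n+1}+te_i\in V$ for all these $t$. Thus the $d+1$ edges of $B_{n+1}$ starting at $c^{n+1}$ lie in $V$. Every other point of $B_{n+1}$ has at least two parents in $B_{n+1}$. Another induction on $\tau$ gives $B_{n+1}\subset V$.

(III) *Conclusion.* By (6.6), there exists $n_0$ such that, with probability at least $1/2$, all the events $E_{n,i}$ with $n\ge n_0$ occur. By (R0), Theorem 2.3 and Step (II),
$$
\mathbb P(B_n\subset V\text{ for all }n\ge n_0)\ge\tfrac12q^{|B_{n_0}|}>0.
$$
The random set $V$ is stationary and ergodic, and all sides of $B_n$ tend to infinity. By the mean ergodic theorem, $|B_n\cap V|/|B_n|\to1-\rho$ in probability. Hence $\rho=0$. ∎

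### 6.4. A condition for survival

**Proposition 6.4.** *If some direction $w$ is $i$-good for no $i\in I$, then $\rho>0$.*

We fix such a $w$ throughout this subsection. Goodness is unchanged when $w$ is multiplied by a positive number, so we assume $w_l\ge1$ for all $l$. Put
$$
\tilde x_l=\frac{x_l}{w_l},\qquad\|x\|=\max_l\tilde x_l-\min_l\tilde x_l,\qquad C_r=\{x\in\mathbb Z^{d+1}:\|x\|\le r\}.
$$
The set $C_r$ is an infinite cylinder with axis $w$. The proof has four steps.

(I) *Crossing a slab.* Fix three distinct indices $i,j,k$, which is possible because $d\ge2$. Define
$$
u(x)=\tilde x_j-\tilde x_k,\qquad H(x)=\tilde x_i-\max_{l\ne i}\tilde x_l+u(x).
$$
The function $H$ is continuous, concave and positively homogeneous. Hence $H(x+y)\ge H(x)+H(y)$. Since $H(e_j)=0$, adding $e_j$ to a vector does not decrease $H$. It increases $u$ by $1/w_j\le1$.

For an integer $L\ge2$, put $S_L=\{-(L-1)<u\le0\}$ and
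$$
X_L=L\wedge\sup\{H(v):\ u(v)\le L,\ -v\to_i0\text{ in }S_L\},\qquad \mu=\sup_{L\ge2}\frac{\mathbb EX_L}{L}.
$$
The choice $v=0$ is allowed, so $0\le X_L\le L$ and $0\le\mu\le1$.

Define $X_{L,N}$ in the same way, with $v$ restricted to $[0,N]^{d+1}$ and $S_L$ replaced by $F=S_L\cap[-N,N]^{d+1}$. By (6.1), $X_{L,N}\uparrow X_L$ as $N\to\infty$. Choose a maximizing $v$ by a fixed rule, and add $e_j$ to it as many times as the constraint $u\le L$ permits. The resulting vector $W$ satisfies
$$
L-1<u(W)\le L,\qquad H(W)\ge X_{L,N},\qquad -W\to_i0\text{ in }F.\tag{6.7}
$$
It is a move of type $i$, with $\ell=L-1$. By concavity, its mean $m$ satisfies $H(m)\ge\mathbb EX_{L,N}\ge0$. Choosing $L$ and $N$ suitably, we get for every $\varepsilon>0$ a move with linear form $u$ such that
$$
u(m)>0,\qquad H(m)\ge(\mu-\varepsilon)^+\,u(m).\tag{6.8}
$$

The next lemma is the Kesten–Hammersley argument [15].

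**Lemma 6.5.** *For all $L\ge2$ and $\varepsilon>0$,*
$$
\sum_{n\ge0}\mathbb P\big(X_{2^nL}\ge(\mu+\varepsilon)2^nL\big)\le\frac2{\varepsilon^2}.
$$

*Proof.* Let $W$ be as in (6.7). Let $W'$ and $X'_{L,N}$ be the values of $W$ and $X_{L,N}$ computed from $(\omega_{x-W})_{x\in F}$. The set $F-W$ always lies in $\{u<-(L-1)\}$. Hence $X'_{L,N}$ is an independent copy of $X_{L,N}$.

We have $u(W+W')\le2L$, and $-(W+W')\to_i0$ in $F\cup(F-W)\subset S_{2L}$. Since $H$ is superadditive,
$$
X_{2L}\ge X_{L,N}+X'_{L,N}.
$$
Put $Z_L=1-X_L/L\in[0,1]$, and define $Z_{L,N}$ and $Z'_{L,N}$ likewise. Then $0\le Z_{2L}\le\frac12(Z_{L,N}+Z'_{L,N})$. Square, take expectations and let $N\to\infty$, to get
$$
\mathbb EZ_{2L}^2\le\tfrac12\mathbb EZ_L^2+\tfrac12(\mathbb EZ_L)^2=\mathbb EZ_L^2-\tfrac12\operatorname{Var}Z_L.
$$
Summing over $L,2L,4L,\dots$ gives $\sum_n\operatorname{Var}Z_{2^nL}\le2$. Since $\mathbb EX_{2^nL}\le\mu2^nL$, Chebyshev's inequality proves the claim. ∎

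(II) *The typical crossing is not steep.* This is the only step that uses the hypothesis on $w$.

**Lemma 6.6.** *We have $\mu<1$.*

*Proof.* Suppose that $\mu=1$, and take $0<\varepsilon<qw_k/w_i$. Rescaling the mean in (6.8), we get $m\in\Gamma_i(p)$ with $u(m)=1$ and $H(m)\ge1-\varepsilon$. In other words,
$$
\tilde m_k=\tilde m_j-1,\qquad\tilde m_i\ge\max_{l\ne i}\tilde m_l-\varepsilon.
$$
By (6.5), the vector $m'=m+w_k(e_k+qe_i)$ belongs to $\Gamma_i(p)$. Since $\tilde m'_k=\tilde m_j$, the maximum over $l\ne i$ is the same for $m'$ as for $m$. But $\tilde m_i'=\tilde m_i+qw_k/w_i>\tilde m_i+\varepsilon$. So $m'$ satisfies (6.3), and $w$ is $i$-good. This is a contradiction. ∎

(III) *Wide empty clusters are rare.* Steps (I) and (II) apply to each of the finitely many triples $(i,j,k)$. We can therefore fix an integer $K\ge4$ such that $\varepsilon=1/K$ satisfies, for the value $\mu$ of every triple,
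$$
\frac{1+\mu-3\varepsilon}{2+6\varepsilon}\ge\mu+\varepsilon.\tag{6.9}
$$
Define the set of scales
$$
\mathcal R=\{2^ns:\ n\ge0,\ s\in\{K+1,\dots,2K\}\}.
$$
For every real $R\ge K$ there exists $r\in\mathcal R$ such that
$$
(1-\varepsilon)r\le R\le r.\tag{6.10}
$$
Indeed, choose $n$ with $2^nK\le R<2^{n+1}K$, and take $s=\lfloor2^{-n}R\rfloor+1$.

Let $A_r$ be the event that $V(C_r)$ contains an oriented path from some point $x$ with $\|x\|\ge(1-\varepsilon)r$ to the origin. This event is increasing in $U$.

**Lemma 6.7.** *We have $\sum_{r\in\mathcal R}\mathbb P(A_r)<\infty$.*

*Proof.* For $i\ne k$, let $A_r^{ik}$ be the event that $A_r$ is realized by a path starting at $-v$, where $\tilde v_i=\max_l\tilde v_l$ and $\tilde v_k=\min_l\tilde v_l$. These events are increasing, and their union is $A_r$. Fix $i,k$ and a third index $j$, and use the notation of Step (I). We extend the path given by $A_r^{ik}$ at both ends to a slab crossing with an unusually large value of $H$.

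*The start.* On $A^{ik}_r$, add $e_j$ to $v$ the smallest number of times needed to get $\tilde v_j\ge\tilde v_i$. The resulting vector $v'$ satisfies
$$
H(v')=\|v\|\ge(1-\varepsilon)r,\qquad u(v')\le r+1,\qquad -v'\to_i0\text{ in }C_r.\tag{6.11}
$$

*The end.* Take a move satisfying (6.8). Let $y$ be the deterministic vector given by Lemma 6.2 after $\lceil(1+\varepsilon)r/u(m)\rceil$ steps. Then $y/r\to(1+\varepsilon)m/u(m)$ as $r\to\infty$. Since $\varepsilon\le1/4$, for all large $r$ we have
$$
r\le u(y)\le(1+2\varepsilon)r,\qquad H(y)\ge(\mu-2\varepsilon)r,\qquad
\mathbb P\big(-y\to_i0\text{ in }\{-2r<u\le0\}\big)\ge\tfrac12.\tag{6.12}
$$

*The crossing.* Write $r=2^ns$ and put $L=2^n(2s+6)$. Since $2^n\le\varepsilon r\le2^{n+1}$,
$$
(2+2\varepsilon)r+2\le L\le(2+6\varepsilon)r.
$$
We have $|u|\le r$ on $C_r$. By (6.12), both $C_r-y$ and $\{-2r<u\le0\}$ are contained in $S_L$.

Suppose that the event in (6.12) occurs, together with the translate of $A_r^{ik}$ by $-y$. Then there is a vector $v'$ with the values of $H$ and $u$ given in (6.11) such that
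$$
-v'-y\ \to_i\ -y\ \to_i\ 0\qquad\text{in }S_L.
$$
Moreover $u(v'+y)\le L$ and $H(v'+y)\ge(1+\mu-3\varepsilon)r$. Since $(1+\mu-3\varepsilon)r\le L$, inequality (6.9) gives $X_L\ge(\mu+\varepsilon)L$.

Both events are increasing, so Theorem 2.3 yields, for large $r$,
$$
\mathbb P(A_r^{ik})\le2\,\mathbb P\big(X_L\ge(\mu+\varepsilon)L\big).
$$
For each $s$, the right-hand side is summable in $n$ by Lemma 6.5. There are finitely many choices of $s$, $i$ and $k$. ∎

(IV) *Conclusion.* We need two deterministic observations.

**Lemma 6.8.** *Let $R\ge K$.*

(i) *If $0\in V\setminus V(C_R)$, then $A_r$ occurs for some $r\in\mathcal R$ with $r\ge R$.*

(ii) *There is an integer $T=T(R)$ with the following property. If $U_x\le\min_la_l$ for all $x$ in $G_t=C_R\cap\{t-T<\tau\le t\}$, then $V(C_R)$ contains no point with $\tau=t$. The cardinality of $G_t$ is bounded uniformly in $t$.*

*Proof.* (i) By (6.1), $0\in V(F)$ for some finite $F$. Let $P$ be the set of points joined to $0$ by an oriented path contained in $V(F)$. If $x\in P$, every parent of $x$ in $V(F)$ belongs to $P$. Induction on $\tau$ gives $P\subset V(P)$.

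Let $R'=\max_{x\in P}\|x\|$. Then $0\in P\subset V(C_{R'})$, so $R'>R$. The event $A_r$ occurs for the scale $r$ associated with $R'$ by (6.10).

(ii) The sections $C_R\cap\{x_0=c\}$ have uniformly bounded cardinality. Let $T$ be such a bound. Under the hypothesis, a point $x\in G_t$ can belong to $V(C_R)$ only through (R2). It then has a parent in $V(C_R)$ other than $x-e_0$.

Starting from a point of $V(C_R)$ with $\tau=t$ and iterating $T$ times, we would find $T+1$ points in one section. This is impossible. Finally, $\|x\|\le R$ keeps $x$ within a bounded distance of the line $\mathbb Rw$, and $\tau(w)>0$. This gives the bound on $|G_t|$. ∎

*Proof of Proposition 6.4.* We first show that $\min_la_l>0$. Suppose that $a_l=0$. Almost surely, $U_{-ne_l}>b$ for infinitely many $n\ge1$. For each such $n$, rules (R0) and (R1) put the segment from $-ne_l$ to $0$ in $V(C_{\|ne_l\|})$. By (6.10), infinitely many events $A_r$ occur. This contradicts Lemma 6.7 and the Borel–Cantelli lemma.

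By Lemma 6.8(ii) with $t=0$, it follows that $\mathbb P(0\notin V(C_R))>0$ for every $R\ge K$. By Lemma 6.7, we can choose $R\ge K$ with $\sum_{r\in\mathcal R,\,r\ge R}\mathbb P(A_r)\le1/2$. Lemma 6.8(i) and Theorem 2.3 now give
$$
\rho\ge\mathbb P\Big(\{0\notin V(C_R)\}\cap\bigcap_{r\in\mathcal R,\,r\ge R}A_r^c\Big)\ge\tfrac12\,\mathbb P(0\notin V(C_R))>0.\qquad∎
$$

### 6.5. Model I

We first show that one of Propositions 6.3 and 6.4 always applies.

**Lemma 6.9.** *For each $p\in\mathcal P$, either some direction is $i$-good for every $i$, or some direction is $i$-good for no $i$.*

*Proof.* Fix $0<\delta<q/(d+1)$ and consider the simplex
$$
\Delta=\Big\{w:\ \sum_lw_l=1,\ w_l\ge\delta\text{ for all }l\Big\}.
$$
Let $D_i$ be the set of $w\in\Delta$ which are not $i$-good. It is closed by (6.4).

Suppose that $w_i=\delta$. Some $j\ne i$ has $w_j\ge1/(d+1)$, and then $q/w_i>1/w_j$. By (6.5), $w$ is $i$-good. Thus $D_i$ does not meet the facet $\{w_i=\delta\}$.

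If the first alternative fails, the sets $D_i$ cover $\Delta$. For $J\subset I$, the face $\{w_l=\delta\text{ for all }l\notin J\}$ is then covered by the sets $D_i$ with $i\in J$. Theorem 2.4 gives a point of $\bigcap_iD_i$. ∎

*Proof of Theorem 3.1.* (i) Suppose that $\rho(p)=0$. By Lemma 6.9 and Proposition 6.4, some direction $w$ is $i$-good for every $i$. By (6.4), this remains true for all $p'$ close to $p$. Proposition 6.3 gives $\rho(p')=0$.

(ii) By Lemma 6.9 and Proposition 6.3, some direction is $i$-good for no $i$ at the parameter $p^*$. Define $C_R$ and $A_r$ from this direction as in Section 6.4, and put $\rho_R(p)=\mathbb P_p(0\notin V(C_R))$. For $p\ge p^*$ and $R\ge K$, Lemma 6.8(i) and monotonicity give
$$
0\le\rho_R(p)-\rho(p)\le\sum_{r\in\mathcal R,\,r\ge R}\mathbb P_{p^*}(A_r).\tag{6.13}
$$
By Lemma 6.7, $\rho_R\to\rho$ uniformly on $\{p\ge p^*\}$. It remains to show that $\rho_R$ is continuous there.

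Let $\rho_{R,n}(p)=\mathbb P_p\big(0\notin V(C_R\cap\{\tau>-nT\})\big)$. This is continuous in $p$, since the event involves finitely many variables $\omega_x$. The events defining $\rho_R$ and $\rho_{R,n}$ agree as soon as the hypothesis of Lemma 6.8(ii) holds at one of the times $t=0,-T,\dots,-(n-1)T$.

These $n$ hypotheses are independent. We showed above that $\min_la_l^*>0$, so each has probability at least some $\kappa>0$, uniformly in $p\ge p^*$. Hence $|\rho_R-\rho_{R,n}|\le(1-\kappa)^n$, and $\rho_R$ is continuous. ∎

*Proof of Corollary 3.2.* The set $\{s:\rho(p(s))>0\}$ is a nonempty proper upper subinterval. It is relatively closed by Theorem 3.1(i), so it has a smallest element $s_c$. Continuity follows from Theorem 3.1(ii). ∎

*Proof of Theorem 3.3.* The species survives for small $\phi$ by Theorem 2.2, which also gives continuity at $\phi=0$. A site $z$ can be occupied only if $z+f_0$ or $z+f_1$ was occupied at the previous time. Hence
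$$
\mathbb P(\eta_t(0)=1)\le2b\,\mathbb P(\eta_{t-1}(0)=1),\tag{6.14}
$$
and there is extinction when $b<1/2$. Apply Corollary 3.2 with $s=1-\phi\in[0,1)$. ∎

### 6.6. Model II

*Proof of Theorem 4.1.* (i) One flock is enough to found a colony. The surviving flocks are the open edges of oriented bond percolation on $\mathbb Z^3$ with parameter $\lambda$. Reversing the paths shows that $\rho(\lambda)$ is the percolation probability. The critical value lies in $(0,1)$, and the percolation probability vanishes there [5, 14]. Upper semicontinuity gives $\rho(\lambda)\to0$ as $\lambda\downarrow\lambda_c$.

(ii) Two flocks are necessary and sufficient. Different sites receive different flocks, so the process is Model I with
$$
a_0=a_1=a_2=\lambda^2,\qquad b=3\lambda^2-2\lambda^3.
$$
This is a continuous increasing curve in $\mathcal P$. There is extinction for small $\lambda$ by (6.14). For $\lambda$ close to $1$ there is survival, by monotonicity and Theorem 2.2 with $1-\phi=\lambda^2$. Corollary 3.2 applies.

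(iii) At least three flocks are necessary. Hence $\mathbb P(\eta_t(0)=1)\le\lambda^3\,\mathbb P(\eta_{t-1}(0)=1)$, and $\rho=0$. ∎

### 6.7. Model III

*Proof of Theorem 5.1.* Put $f_0=(-1,-1)$ and $\mathbf e=(1,1,1)$. Let $U_z$, $z\in\mathbb Z^2$, be independent and uniform on $(0,1)$, and declare $z$ destroyed when $U_z>1-h$.

As in Section 6.1, associate with $x\in\mathbb Z^3$ the site $z(x)=-\sum_ix_if_i$ at time $\tau(x)$, and put $U_x=U_{z(x)}$. The parents of $x$ again correspond to the sources of $z(x)$. Thus $\rho(h)=\mathbb P(0\notin V)$, where $V$ is defined with $a_0=a_1=a_2=b=1-h$.

The only change is in the law of the field. Since $z(x)=z(y)$ exactly when $x-y\in\mathbb Z\mathbf e$, the field is constant on each line parallel to $\mathbf e$, and independent on different lines. It is still stationary and ergodic, and Theorem 2.3 still applies.

In Definition 6.1 we now admit only linear forms with $u(\mathbf e)=0$. For such a form, the variables in $\{u>c\}$ are independent of those in $\{u\le c\}$. This is the independence used in Lemmas 6.2 and 6.5. The move giving (6.5) is admissible, and so are the moves (6.7) when $w=\mathbf e$.

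Two further facts about the field were used in Sections 6.3 and 6.4, and both remain true. The variables on a coordinate axis are independent. On a finite set, all variables lie in a given nondegenerate subinterval of $(0,1)$ with positive probability. Hence (6.4) and Propositions 6.3 and 6.4 hold for $w=\mathbf e$ and $0<h\le1$.

Lemma 6.9 is replaced by symmetry. The law of the field and the rules (R0)–(R2) are invariant under permutations of the coordinates. So $\mathbf e$ is $i$-good either for every $i$ or for none. It follows that $\rho(h)=0$ if and only if $\mathbf e$ is $i$-good for every $i$, which is an open condition on $h$. Since $h_c>0$, we conclude that $\rho(h_c)>0$.

Finally, (6.13) holds for $h\le h_c$, with $h_c$ in place of $p^*$. The cylinder $C_R$ consists of finitely many lines parallel to $\mathbf e$, so $\rho_R$ is a polynomial in $h$. Therefore $\rho$ is a uniform limit of continuous functions on $[0,h_c]$. ∎
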